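\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sK}{\mathsf K}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}

\title{Universality of the upper tail large deviations\\ of the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a Gaussian random walk in a smooth bounded random potential at any fixed temperature. No exact formulas or explicit stationary measures are known for this polymer. For deviations of every size between $n^{1/3}$ and $n$, we prove that its free energy satisfies the metric-level large deviation principle of the directed landscape, whose rate function is the Kruzhkov entropy. The model enters only through its growth rate and the diffusivity of its increments. We also obtain the Tracy--Widom tail constant $4/3$, Kardar's cubic law for small moments, and the large deviation principle of the directed geodesic for the polymer path.
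\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The free energy of a planar directed polymer behaves like a random directed metric. On large scales it should look like the directed landscape of \citet{DOV}, whatever the law of the disorder. \citet{DDV} computed the upper tail large deviations of the landscape from the tails of the Tracy--Widom law, and suggested that their methods should reach models that are not integrable. For such a model one can ask more than whether some rate function exists. Is their rate function itself universal? We show that it is, for a family of polymers with arbitrarily strong disorder.

Let $\omega_t$, $t\in\mathbb Z$, be independent white noises on $\R$. Let $\varphi\not\equiv0$ be smooth, even, compactly supported and nonincreasing on $[0,\infty)$. Let $v:\R\to\R$ be smooth, with $v'>0$ and with $v,v',v''$ bounded. Set
$$
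\xi_t=\varphi*\omega_t,\qquad V_t(x)=v(\xi_t(x)).
$$
For example, $v=\beta\tanh$ is allowed for every inverse temperature $\beta>0$. For integers $s<t$, the \textbf{free energy} is
$$
F(x,s;y,t)=\log \mathbb E^{\rm br}\exp\Big(\sum_{s<j<t}V_j(X_j)\Big),
$$
where $X$ is a standard Brownian bridge from $(x,s)$ to $(y,t)$. This is the polymer of the randomly kicked viscous Burgers equation, see \citet{BL}. Put $F=0$ for integers $t\le s$, and interpolate linearly in each time variable.

Let $d(x,s;y,t)=-(y-x)^2/(t-s)$ be the Dirichlet metric. Let $\mathcal C$ be the space of functions $d+f$ on $\{s<t\}$ with $f$ continuous on $\{s\le t\}$, with uniform convergence on bounded sets. To see deviations of size $r_n$ over a time $n$, define
\begin{equation}\label{e:Ln}
\cL_n(x,s;y,t)=d(x,s;y,t)+\frac{F(x\sqrt{2nr_n},ns;\,y\sqrt{2nr_n},nt)-\gamma n(t-s)}{r_n},
\end{equation}
where $\gamma=\lim EH_n/n$ and $H_n=F(0,0;0,n)$.

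\begin{theorem}\label{t:main}
There is a constant $D=D(\varphi,v)\in(0,\infty)$ with the following property. Suppose that $r_n/n^{1/3}\to\infty$ and $r_n/n\to0$, and let
$$
a_n=\frac{\sqrt2}{D}\,\frac{r_n^{3/2}}{n^{1/2}}.
$$
Then for every Borel set $A\subset\mathcal C$,
$$
-\inf_{A^\circ}I\le\liminf_{n\to\infty}\frac{\log P(\cL_n\in A)}{a_n}\le\limsup_{n\to\infty}\frac{\log P(\cL_n\in A)}{a_n}\le-\inf_{\bar A}I,
$$
where $I$ is the rate function of the directed landscape.
\end{theorem}

The range of $r_n$ cannot be enlarged. When $r_n$ is of order $n^{1/3}$ the speed stays bounded. When it is of order $n$ the answer depends on the model, since $F$ grows at most linearly.

\subsection{The rate function and the constant $D$}

We recall the definition of $I$ from \citet{DDV}. For a path $\pi\in H^1$ write $|\pi|_d=-\int\pi'^2$, and let $\mathfrak g\pi$ be its graph. A \textbf{network} is a countable family of such paths with disjoint interiors. Let $\mu$ be a measure carried by the graphs of a network, with a density $\rho_\mu$ with respect to time along each path. Its \textbf{Kruzhkov entropy} and its metric are
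$$
\mathcal K(\mu)=\int\sqrt{\rho_\mu}\,d\mu,\qquad e_\mu(p;q)=\sup_{\pi:p\to q}\ \mu(\mathfrak g\pi)+|\pi|_d .
$$
Then $I(e_\mu)=\frac43\mathcal K(\mu)$ when $\mathcal K(\mu)<\infty$, and $I=\infty$ at all other points of $\mathcal C$.

The constant $D$ can be read off from typical fluctuations, and it also governs the moment Lyapunov exponent $\Lambda(q)=\lim n^{-1}\log Ee^{qH_n}$.

\begin{theorem}\label{t:cubic}
If $n^{0.65}\le x_n=o(n^{2/3})$, then
$$
\operatorname{Var}\big(F(x_n,0;0,n)-F(0,0;0,n)\big)=(D+o(1))\,x_n .
$$
With the same constant, as $q\downarrow0$,
$$
\Lambda(q)=\gamma q+\frac{D^2}{24}\,q^3+o(q^3).
$$
\end{theorem}

The cubic term is the one found by \citet{Kardar} for white noise using the Bethe ansatz. Its relation to $D$ is the prediction of KPZ scaling theory, see \citet{KMH}.

\subsection*{Applications and the proof}

Section \ref{s:app} records three consequences: the sharp one-point tail, the behaviour of the speed-$n$ rate function near its zero, and a large deviation principle for the polymer path.

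The proof compares two quantities attached to polymers $X<Y$ with a common endpoint. The first is the probability $M_t$ that they first meet during step $t$. The second is a local attractive force $K_t$, which acts when they are close but have not yet met. A Gaussian integration by parts shows that after tilting the environment by $e^{qH_n}$, the mean slope of the free energy is about $q\sum_tK_t$. A profile of slope $w$ grows at the excess rate $w^2/2$. Since $\sum_tM_t=1$, the cubic law amounts to saying that $K_t$ may be replaced by $\kappa M_t$ for a constant $\kappa$. Then $D=2\kappa$.

A local computation shows that $K$ and $M$ are comparable. This already gives the exponents $1/3$ and $2/3$, with tail bounds. The main work is the ratio limit, Theorem \ref{t:ratio}, which says that the neighbourhood of the meeting point forgets the boundary conditions. We prove it by building bottlenecks around the meeting point at many scales. A first meeting requires a near tie between two routes, and we arrange this tie by shearing the environment. Once the one-point tail is known, the deterministic theory of \citet{DDV} identifies the rate function.

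\subsection*{A partial review of previous work}

The rate function $I$, its structure, and the passage from one-point tails to metrics are due to \citet{DDV}. \citet{DT24} computed several of its marginals. Sharp upper tails are known for solvable models; see for example \citet{EJS} for exponential last passage percolation, and \citet{DT21} and \citet{GH22} for the KPZ equation.

Without solvability, \citet{Verges} and \citet{Agarwal} proved metric-level principles at speed $n$, with rate functions that depend on the model. \citet{GH23} obtained the tail exponent $3/2$ for general last passage percolation, assuming curvature and weaker tail bounds at scale $n^{1/3}$. For models with product stationary measures, upper tail bounds with this exponent were proved by \citet{LS} and \citet{KSZ}.

According to Section 1.1 of \citet{KSZ}, preprints from December 2026 by Armstrong and by Bou-Rabee, Yang and Zhang report convergence to the directed landscape for planar first and last passage percolation. We know them only through that account and use nothing from them. In view of them, we claim no priority for the exponents $1/3$ and $2/3$ in a non-integrable model. Convergence in law, which we do not prove here, gives a statement like Theorem \ref{t:main} only when $r_n/n^{1/3}$ diverges at some unspecified slow rate. It does not determine $\Lambda$.

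Integration by parts followed by switching two paths at their first meeting was used by \citet{GQ} for the KPZ equation, by \citet{RSZZ} for the O'Connell--Yor polymer, and by \citet{GQX} for the directed landscape. In those models the force is exactly a meeting probability, so no ratio limit is needed. Our ratio limit is in the spirit of \citet{Kesten} and \citet{GPS} for critical percolation.

\subsection*{Organization}

Applications are stated in Section \ref{s:app}. Section \ref{s:prelim} introduces the force, and Section \ref{s:kpz} derives bounds at the KPZ scale. Sections \ref{s:ratio} and \ref{s:regen} prove the ratio limit. Section \ref{s:onepoint} proves Theorem \ref{t:cubic} and the one-point tail. Sections \ref{s:upper} and \ref{s:lower} prove Theorem \ref{t:main}, and Section \ref{s:path} treats the polymer path.

\section{Applications}\label{s:app}

The first consequence is that the Tracy--Widom tail holds throughout the moderate deviation range. We prove it in Section \ref{s:onepoint}, on the way to Theorem \ref{t:main}.

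\begin{corollary}\label{c:tail}
If $z_n\to\infty$ and $z_n=o(n^{2/3})$, then
$$
P\big(H_n\ge\gamma n+z_n(D^2n/2)^{1/3}\big)=\exp\big(-(\tfrac43+o(1))z_n^{3/2}\big).
$$
\end{corollary}

Since the sequence $z_n$ is arbitrary, a diagonal argument gives the following.

\begin{corollary}
As $\delta\downarrow0$, the upper and lower limits in $n$ of $-n^{-1}\log P(H_n\ge(\gamma+\delta)n)$ are both asymptotic to $\frac{4\sqrt2}{3D}\delta^{3/2}$.
\end{corollary}

The rate function of the directed geodesic is
$$
J(\pi)=\inf\{I(e):\pi\text{ is an $e$-geodesic from $(0,0)$ to $(0,1)$}\},
$$
see Theorem 2.5 of \citet{DDV}.

\begin{theorem}\label{t:path}
Let $X$ be the polymer from $(0,0)$ to $(0,n)$, averaged over the environment. For $r_n$ as in Theorem \ref{t:main}, the paths $t\mapsto X_{nt}/\sqrt{2nr_n}$ satisfy the large deviation principle in $C([0,1])$ with speed $a_n$ and rate function $J$.
\end{theorem}

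\citet[Corollary 2.9]{DDV} show that the infimum of $J$ over $\{\|\pi\|_\infty\ge a\}$ is $32a^3/3$. So if $x_n/n^{2/3}\to\infty$ and $x_n=o(n)$, then
$$
P\big(\max_t|X_t|\ge x_n\big)=\exp\Big(-\big(\tfrac{16}3+o(1)\big)\frac{x_n^3}{Dn^2}\Big).
$$

\section{Preliminaries}\label{s:prelim}

Constants $c,C$ depend only on $\varphi$ and $v$. The covariance $R=\varphi*\varphi$ is even, nonincreasing on $[0,\infty)$, and supported in some interval $[-L,L]$. We call $\omega_t$ \textbf{row} $t$. The rows of a slab $[s,t]$ are those strictly between $s$ and $t$.

The \textbf{weight} of a set of paths is the integral of $\exp\sum V_j(X_j)$ over that set against Wiener measure. Restrictions on where a path may go are imposed at integer times only. Let $Z(x,s;y,t)$ be the weight of all paths from $(x,s)$ to $(y,t)$, as a density in $y$, and put
$$
T(x,s;y,t)=F(x,s;y,t)-\frac{(y-x)^2}{2(t-s)}=\log Z(x,s;y,t)+\tfrac12\log 2\pi(t-s).
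$$
A \textbf{polymer} is a path sampled in proportion to weight, with its endpoints either fixed or weighted by given measures. We write $\sP$ and $\langle\cdot\rangle$ for probability and expectation over independent polymers in a fixed environment.

We will use the following elementary facts.

\emph{Symmetry.} The law of the environment is preserved by reflections in space and in time, and by translating each row by its own deterministic amount. In particular, the law of $F(x,s;y,t)$ depends only on $t-s$.

\emph{Monotonicity.} Weights are increasing functions of the white noises, so the Harris inequality applies to them. Switching two paths at a meeting point shows that the cross ratio
$$
\frac{Z(x,s;y',t)Z(x',s;y,t)}{Z(x,s;y,t)Z(x',s;y',t)},\qquad x<x',\ y<y',
$$
is the probability that the polymers $x\to y$ and $x'\to y'$ meet. It is therefore at most $1$, and one-time marginals of a polymer are stochastically increasing in its endpoints.

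\emph{Boundedness.} Changing one row changes all weights by a bounded factor. A polymer of duration $m$ has density at most $e^{Cm}$ with respect to the bridge. The derivative $\partial_xF$ is the difference between the means of $X_{s+1}$ under these two laws. Hence $F$ is $C\sqrt m$-Lipschitz in $x$, and likewise in $y$. At an intermediate time $r$ the polymer is within $Cm$ of its chord with probability at least $1/2$. Integrating over its position gives the \textbf{composition law}
\begin{equation}\label{e:comp}
T(x,s;y,t)=\max_z\,\big[T(x,s;z,r)+T(z,r;y,t)\big]+O(\log(t-s)).
\end{equation}

By \eqref{e:comp}, $EH_n$ and $\log Ee^{qH_n}$, $q>0$, are superadditive up to logarithmic errors. So $\gamma$ and $\Lambda(q)$ exist. \emph{From now on we replace $v$ by $v-\gamma$, so that $\gamma=0$.}

\subsection{Two polymers}

Let $X,Y$ be independent polymers on $[s,n]$ with the same terminal measure, and with initial measures such that $X_s<Y_s$. Let $t^*$ be the first real time at which they meet. Define
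\begin{align*}
M_t&=\sP(t<t^*\le t+1),\\
K_t&=\big\langle\one(t^*>t)\,|R'(Y_t-X_t)|\,v'(\xi_t(X_t))\,v'(\xi_t(Y_t))\big\rangle .
\end{align*}
Switching the paths after $t^*$ preserves their joint law. Thus, for $t<n$,
\begin{equation}\label{e:switch}
\sP(t^*\le t)=2\sP(Y_t<X_t),\qquad K_t=\big\langle R'(X_t-Y_t)\,v'(\xi_t(X_t))\,v'(\xi_t(Y_t))\big\rangle,
\end{equation}
and the laws of $X_t$ and $Y_t$ are within $\sP(t^*>t)$ in total variation.

\begin{lemma}\label{l:contact}
Let $s<t\le n-2$.
\begin{enumerate}
\item[(a)] $K_t\le CM_t$. In particular $\sum_{t<n}K_t\le C$.
\item[(b)] Given positions at time $t-1$ at distance $\Delta$, the polymers meet in $[t-1,t+1]$ with probability at most $Ce^{-c\Delta^2}$.
\item[(c)] Suppose that $G,G'\ge0$ satisfy $G(\omega)\le CG'(\omega')$ whenever $\omega,\omega'$ differ only in row $t+1$. Then $E[GM_t]\le CE[G'K_{t+1}]$.
\end{enumerate}
\end{lemma}

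\begin{proof}
Let $\hat K_t$ be $K_t$ without the factors $v'$. We first show that
\begin{equation}\label{e:sandwich}
\hat K_t\le CM_t,\qquad M_t\le C\hat K_{t+1}.
\end{equation}
Condition on the paths up to time $t-1$, on the event $t^*>t-1$. Let their positions be $m\pm\Delta/2$. At the cost of bounded factors, delete rows $t$ and $t+1$. Both paths are then Brownian motions weighted by one measure $\nu$ at time $t+2$.

Let $A$ be a functional of $Y-X$ on $[t-1,t+2]$. Run a Brownian motion of variance $2$ from $\Delta$ for time $3$, and let $A(w)$ be the density of its endpoint at $w$, weighted by $A$. The sum and the difference of two Brownian motions are independent. So, up to a factor that does not depend on $A$,
$$
\langle A\rangle=\iint A(y'-y)\,e^{(y'-y)^2/12}\,\tilde\nu(dy)\tilde\nu(dy'),\qquad\tilde\nu(dy)=e^{-(y-m)^2/6}\nu(dy).
$$
Say that $A$ has \emph{upper size} $a$ if $A(w)e^{w^2/12}\le Cae^{-c|w|}$ for all $w$, and \emph{lower size} $a$ if $A(w)\ge ca$ for $|w|\le1$. Cutting $\R$ into unit intervals and using Cauchy--Schwarz,
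$$
\iint e^{-c|y'-y|}\,d\tilde\nu\,d\tilde\nu\le C\iint\one(|y'-y|\le1)\,d\tilde\nu\,d\tilde\nu .
$$
So if $A$ has upper size $a$ and $A'$ has lower size $a'$, then $\langle A\rangle\le C(a/a')\langle A'\rangle$.

Let $g_r$ be the centered Gaussian density of variance $2r$. The difference killed at $0$ has density $g_r(w-\Delta)-g_r(w+\Delta)$ at time $r$, and its hitting time of $0$ has density $\Delta r^{-1}g_r(\Delta)$. These formulas give the following sizes.
$$
\begin{array}{l|l|l}
\text{functional}&\text{upper size}&\text{lower size}\\\hline
\hat K_t&(\Delta\wedge1)e^{-(\Delta-L)_+^2/4}&\\
M_t&\Delta(1+\Delta^2)^{-1}e^{-\Delta^2/8}&\Delta(1+\Delta^2)^{-1}e^{-\Delta^2/8}\\
\hat K_{t+1}&&\Delta e^{-\Delta^2/8}\\
\one(t^*\le t+1),\ \Delta\ge1&e^{-\Delta^2/9}&\\
1&&e^{-(\Delta+1)^2/12}
\end{array}
$$
For the fourth line, note that $g_{3-r}(w)e^{w^2/12}\le Ce^{-rw^2/36}$ and $\Delta^2/4r\ge\Delta^2/9+\Delta^2/36r$ for $r\le2$. The table proves \eqref{e:sandwich} and (b). Part (a) follows because $v'$ is bounded.

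For (c), let $\omega'$ be $\omega$ with row $t+1$ resampled, and let $\tilde\xi$ be the new Gaussian field in that row. We have $E[v'(\tilde\xi(x))v'(\tilde\xi(y))]\ge c$ for all $x,y$. Insert this factor in $E[G\hat K_{t+1}]$, and then replace $\omega$ by $\omega'$ in the remaining factors. This costs a constant and gives $E[G'K_{t+1}]$.
\end{proof}

\subsection{Integration by parts}

Given numbers $a_t$, let $\partial^a$ denote the derivative at $\beta=0$ when each $V_t$ is replaced by $V_t(\cdot+\beta a_t)$. Write $\mathrm D_{t,y}$ for the functional derivative with respect to $\xi_t(y)$. If $Z$ is a partition function whose polymer has density $\rho_t$ at time $t$, then $\mathrm D_{t,y}\log Z=v'(\xi_t(y))\rho_t(y)$.

\begin{lemma}\label{l:ibp}
If $G$ is a smooth function of finitely many log-partition functions, then
$$
E[G\,\partial^a\log Z]=\sum_ta_t\,E\iint R'(x-y)\,\mathrm D_{t,x}\log Z\ \mathrm D_{t,y}G\,dx\,dy .
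$$
\end{lemma}

\begin{proof}
We have $\partial^a\log Z=\sum_ta_t\int\xi_t'(x)v'(\xi_t(x))\rho_t(x)dx$ and $\operatorname{Cov}(\xi'_t(x),\xi_t(y))=R'(x-y)$. Integrate by parts in the Gaussian variable $\xi_t'(x)$. All terms are integrable because the potential is bounded. The derivative of $v'(\xi_t(x))\rho_t(x)$ is a multiple of $\delta_x(y)$ plus a kernel symmetric in $x$ and $y$. Neither contributes, since $R'$ is odd.
\end{proof}

For the same reason, dependence of $G$ on $\log Z$ itself contributes nothing to the right side.

Write $F_x=F(x,0;0,n)$, and let $P_q$ be the law of the environment tilted by $e^{qF_0}$. Unless stated otherwise, $X$ and $Y$ now go from $(0,0)$ and $(x,0)$ to $(0,n)$, where $x>0$. Taking $a_t=1-t/n$ gives $\partial^aF_x=\partial_xF_x$. So by \eqref{e:switch}, for smooth $g$,
\begin{equation}\label{e:force}
E\big[g(F_0,F_x)\,\partial_xF_x\big]=-E\Big[\partial_1g(F_0,F_x)\sum_t(1-t/n)K_t\Big].
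\end{equation}
In particular,
\begin{equation}\label{e:slope}
-\partial_xE_qF_x=q\sum_t(1-t/n)E_qK_t .
\end{equation}
Taking $a_t=t/n$ gives $\partial^aF_x=\langle Y_{n-1}\rangle-x/n$ and $\partial^aF_0=\langle X_{n-1}\rangle$. Therefore
\begin{equation}\label{e:end}
E_q\langle Y_{n-1}-X_{n-1}\rangle+q\sum_t(t/n)E_qK_t=x/n .
\end{equation}
For $q>0$ both terms on the left are nonnegative.

\section{Bounds at the KPZ scale}\label{s:kpz}

Let $\psi(q)=\log Ee^{q(H_n-EH_n)}$. For fixed $n$, the variables $F_0$ and $F_x$ become independent as $x\to\infty$, because the potential is bounded and has finite range. Integrating \eqref{e:slope} gives
\begin{equation}\label{e:psi}
\psi'(q)=q\int_0^\infty\sum_t(1-t/n)E_qK_t\,dx .
\end{equation}

\subsection{Upper bounds}

\begin{proposition}\label{p:moments}
For all $n$, $q$ and $x$,
$$
\psi(q)\le C(1+|q|^3n),\qquad Ee^{q(F_x-F_0)}\le e^{Cq^2|x|}.
$$
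\end{proposition}

\begin{proof}
By \eqref{e:force} and Lemma \ref{l:contact}(a), $\partial_xEe^{q(F_x-F_0)}\le Cq^2Ee^{q(F_x-F_0)}$ for $x>0$. This proves the second bound.

Let $\Psi(q)=\max(\psi(q),\psi(-q))$, and suppose $0<|q|\le1$. By Lemma \ref{l:contact}(a) and \eqref{e:switch},
$$
\sum_t(1-t/n)K_t=\frac1n\sum_{t<n}\sum_{s\le t}K_s\le\frac Cn\sum_{0<t<n}\sP(Y_t-X_t\le L).
$$
Fix $t$, and put $\Sigma=t(n-t)/n$ and $m=(x(n-t)/n-L)_+$. An exponential tilt of a Brownian bridge is a deterministic shift. So $\langle e^{\lambda X_t}\rangle=\exp(\lambda^2\Sigma/2+F'-F_0)$, where $F'$ has the law of $H_n$. The same holds for $Y_t-x(n-t)/n$. Chernoff's bound with $\lambda=m/2\Sigma$ gives
$$
\sP(Y_t-X_t\le L)\le\exp\big(-m^2/4\Sigma+F'-F_0+F''-F_x\big),
$$
where all four free energies have the law of $H_n$. A probability is at most its $|q|$-th power. H\"older's inequality with five factors and $\psi\ge0$ then give
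$$
E_q\sP(Y_t-X_t\le L)\le\min\big(1,\exp(-|q|m^2/4\Sigma+\Psi(5q))\big).
$$
The integral of this over $x$ is at most $\frac n{n-t}\big(L+C\sqrt{\Sigma(1+\Psi(5q))/|q|}\big)$. Summing over $t$ in \eqref{e:psi},
$$
|\psi'(q)|\le C|q|\log n+C\sqrt{|q|n(1+\Psi(5q))}.
$$
Hence $\Psi(q)\le C(1+q^3n)+C\sqrt{q^3n(1+\Psi(5q))}$ for $0<q\le1$. For $q\ge1$ we have trivially $\Psi(q)\le Cqn\le Cq^3n$. So the finite number $A=\sup_{q>0}(1+\Psi(q))/(1+q^3n)$ satisfies $A\le C+C\sqrt A$, and thus $A\le C$.
\end{proof}

For a slab $S$ of duration $m$ and a center $x_0$, let $B(S,x_0)$ be the least $B\ge1$ such that for all $x,y$ and all integers $s<t$ in $S$,
\begin{equation}\label{e:shape}
|F(x,s;y,t)|\le m^{1/12}(t-s)^{1/4}\Big(B+\log\Big(2+\frac{|x-x_0|+|y-x_0|}{m^{2/3}}\Big)\Big).
\end{equation}
It depends only on the rows of $S$.

\begin{proposition}[Shape bound]\label{p:shape}
$P(B(S,x_0)>r)\le Ce^{-cr^{3/2}}$.
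\end{proposition}

\begin{proof}
By symmetry, the second bound of Proposition \ref{p:moments} holds for increments in either endpoint. By chaining, the oscillation of $F(\cdot,0;\cdot,l)$ on a square of side $l^{2/3}$ is $l^{1/3}$ times a uniformly sub-Gaussian variable. With \eqref{e:comp} this gives $|EH_{2l}-2EH_l|\le Cl^{1/3}$. Summing over doublings and using $\gamma=0$, we get $|EH_l|\le Cl^{1/3}$. So by the first bound of Proposition \ref{p:moments}, the supremum of $|F|$ on such a square exceeds $rl^{1/3}$ with probability at most $Ce^{-cr^{3/2}}$.

Take a union bound over these squares, and over all time intervals of length at most $4m$ near $S$ that consist of one dyadic interval or two adjacent ones of equal length. The factor $(l/m)^{1/12}$ absorbs the logarithm of their number. This proves \eqref{e:shape} for such intervals, with $C\log^{2/3}$ in place of $\log$.

For a general interval, split the chord into dyadic pieces. Then \eqref{e:comp} gives the lower bound on $F$, with an extra error $C\log^2(t-s)$. For the upper bound, extend the chord to a union of two adjacent dyadic intervals of comparable length, and use \eqref{e:comp} with the lower bound on the two extensions. Finally, $C\log^{2/3}w\le\log w+C'$ for $w\ge2$.
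\end{proof}

The density of a polymer from $p$ to $q$ at $(z,r)$ is the bridge density times $\exp(F(p;z,r)+V_r(z)+F(z,r;q)-F(p;q))$. Suppose that $p,q$ lie in $S$ within $Hm^{2/3}$ of $x_0$, and that $r$ is within time $m'$ of one of them. Then \eqref{e:shape} gives
\begin{equation}\label{e:dev}
\sP\Big(|X_r-\text{chord}|>C\sqrt{m'm^{1/3}(B+\log(2+H))}\Big)\le e^{-m^{1/3}}.
\end{equation}
This only needs \eqref{e:shape} with the prefactor $Cm^{1/3}$.

\subsection{Coalescence and lower bounds}

\begin{lemma}\label{l:coal}
For $0<q\le1$ and $x\ge1$,
$$
E_q\langle t^*\rangle\le Cx/q,\qquad E\,\sP(t^*>t)\le C\sqrt{xn^{1/3}/t}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:contact}(c) and \eqref{e:end}, $\sum_{t=1}^{n-2}(t+1)E_qM_t\le Cx/q$. Condition on $t^*>n-1$ and on the positions at time $n-2$, at distance $\Delta$. Up to bounded factors, $Y_{n-1}-X_{n-1}$ has density proportional to $\sinh(\Delta w/2)e^{-w^2/2}$ on $w>0$, so its mean is at least $c$. By switching, $M_{n-1}\le C\langle Y_{n-1}-X_{n-1}\rangle$, and \eqref{e:end} gives $nE_qM_{n-1}\le Cx$. This proves the first bound.

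For the second, take $q=n^{-1/3}$. By Cauchy--Schwarz,
$$
E\,\sP(t^*>t)\le\big(e^{\psi(q)+\psi(-q)}E_q\sP(t^*>t)\big)^{1/2}.\qedhere
$$
\end{proof}

Consider polymers $X:-x\to-x$ and $Y:x\to x$ on $[0,n]$. Compare each with the polymer $x\to-x$, using Lemma \ref{l:coal} and its time reversal. For $x\ge1$ and $n/3\le t\le2n/3$ this gives
\begin{equation}\label{e:cross}
E\,\big|\sP(Y_t<X_t)-\tfrac12\big|\le C\sqrt{x/n^{2/3}} .
\end{equation}
So there is $c_0>0$ such that, for large $n$,
\begin{equation}\label{e:crossratio}
P\big(\text{all cross ratios of $Z(\cdot,0;\cdot,n)$ on $[-c_0n^{2/3},c_0n^{2/3}]^2$ are at least $\tfrac14$}\big)\ge\tfrac34 .
\end{equation}

\begin{proposition}\label{p:lower}
For $0<q\le1$ we have $\psi(q)\ge cq^3n-C$. For $1\le z\le cn^{2/3}$ we have $P(H_n\ge zn^{1/3})\ge e^{-Cz^{3/2}}$.
\end{proposition}

\begin{proof}
Let $C\le x\le cqn$. Lemmas \ref{l:contact}(b) and \ref{l:coal} give $E_q\sP(1<t^*\le n/4)\ge1/2$. By Lemma \ref{l:contact}(c), the integrand in \eqref{e:psi} is at least $c$. Hence $\psi'(q)\ge cq^2n$ once $qn\ge C$, which proves the first claim. The second follows from the Paley--Zygmund inequality for $e^{qH_n}$ with $q=C\sqrt z\,n^{-1/3}$, and Proposition \ref{p:moments}.
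\end{proof}

In particular $cq^3\le\Lambda(q)\le Cq^3$ for $0<q\le1$.

\section{The ratio limit theorem}\label{s:ratio}

For a large integer $N$, put
$$
k=\lfloor(\log N)^{1/30}\rfloor,\qquad \ell=\lfloor N^{1/10}\rfloor .
$$
A \textbf{block} of scale $j$ is a set of integers $[i2^j,(i+1)2^j)$. Fix $A\ge1$. We call $(n,x,\mathcal T,G)$ \textbf{admissible} for $N$ if:
\begin{itemize}
\item $2^{8N}\le n\le2^{100N}$ and $0<x\le n^{2/3}\log n$;
\item $\mathcal T\subset[n^{0.9},n-n^{0.9}]$ is a union of blocks of scale $N$;
\item $G>0$ is a function of the environment with $EG=1$ and $EG^2\le n^A$, and changing one row changes $\log G$ by at most $n^{-1/4}$.
\end{itemize}

\begin{theorem}\label{t:ratio}
There is $\kappa\in(0,\infty)$ such that for every $A$, uniformly over admissible data,
$$
\sum_{t\in\mathcal T}E\big[G\,(K_t-\kappa M_t)\big]\to0\qquad\text{as }N\to\infty .
$$
\end{theorem}

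We call a quantity \textbf{negligible} if it is eventually smaller than every power of $1/n$, uniformly over admissible data. By Cauchy--Schwarz, an event of negligible probability stays negligible when weighted by $G$. For example, \eqref{e:dev} with $B\le\log n$ shows that
\begin{equation}\label{e:early}
E[G\,\sP(t^*\le3n^{0.9})]\text{ is negligible if }x\ge n^{0.63}.
\end{equation}

\subsection{Markers and windows}

We first replace the two starting points by one initial measure and a marked point. For $b\in\R$, let $\sP_b$ be the polymer from $\delta_0+e^b\delta_x$ to $(0,n)$. Let $Z_b$ be its partition function and $\rho_t$ its density at time $t$. For $s<t$ and $z\in\R$, take two independent samples of $\sP_b$, and let $t^*$ be their first meeting after time $s$. Define $M_t(s,z)$ and $K_t(s,z)$ like $M_t$ and $K_t$, with the extra factor $\one(X_s\le z<Y_s)$. Since $\int\sP_b(X_0=0)\sP_b(X_0=x)\,db=1$,
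\begin{equation}\label{e:mixture}
M_t=\int M_t(0,x/2)\,db,\qquad K_t=\int K_t(0,x/2)\,db .
\end{equation}
The range $|b|>Cn$ contributes negligibly, and we discard it.

The \textbf{marker} is the dual of the backward polymer in the sense of \citet{Siegmund}. Given $b$ and the environment, it is the Markov chain with $z_0=x/2$ and
\begin{equation}\label{e:dual}
\Pi(z_t\le y\mid z_s=z)=\sP_b(X_s>z\mid X_t=y).
\end{equation}
For $t=s+1$ the right side is a distribution function in $y$, and this defines the chain. The identity for all $s<t<n$ follows by induction. The law of the marker up to time $s$ depends only on earlier rows.

Let $w(y)$ be the right side of \eqref{e:dual}. By switching, the density of $(X_t,Y_t)$ at $y<y'$, on the event that $X_s\le z<Y_s$ and $t^*>t$, is $\rho_t(y)\rho_t(y')(w(y')-w(y))$. Therefore
\begin{equation}\label{e:tower}
M_t(s,z)=\Pi\big[M_t(s',z_{s'})\mid z_s=z\big],\qquad s\le s'<t,
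\end{equation}
and the same holds for $K$.

The next lemma fixes two constants.

\begin{lemma}\label{l:std}
There are $u\in(0,1/4)$ and a power of two $\lambda\in(0,1/2)$ with the following property for large $\tau$. Let $s\in[-\lambda\tau,-\lambda\tau/2]$ and $s'\in[2\tau,(2+\lambda)\tau]$. Let $X,Y$ be polymers on $[s,s']$ with deterministic initial measures on $-[u/2,2u]\tau^{2/3}$ and $[u/2,2u]\tau^{2/3}$, and a common deterministic terminal measure on $[-u,u]\tau^{2/3}$. Then $E\,\sP(0<t^*\le\tau)\ge3/4$.
\end{lemma}

\begin{proof}
By \eqref{e:switch}, monotonicity in the endpoints and \eqref{e:cross}, we have $E\,\sP(t^*>\tau)\le C\sqrt u$. Fix a small $u$. By \eqref{e:dev} with $m'=\lambda\tau$, the mean of $\sP(t^*\le0)=2\sP(Y_0<X_0)$ is small when $\lambda$ is small.
\end{proof}

Let $U=[i\tau,(i+1)\tau)$ be a block of scale $j$, where $\tau=2^j$, and put $\sigma=\tau^{1/3}$. The \textbf{window} of $U$ is the slab
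$$
W=[s,s']=[(i-\lambda)\tau,\ (i+2+\lambda)\tau].
$$
For a time $t$, write $W_j=[s_j,s_j']$ for the window of the block of scale $j$ containing $t$. These windows are nested. Both components of $W_j\setminus W_{j-1}$ have duration comparable to $2^j$.

In the term with index $t$ in Theorem \ref{t:ratio}, replace $G$ by its conditional expectation given the rows outside $W_N$. This changes it by a factor $1+O(2^{-N})$. We still call it $G$. Define a measure on quadruples $(t,b,\omega,\text{marker})$, $t\in\mathcal T$, by
$$
dQ=G\,M_t(t-1,z_{t-1})\,db\,dP\,d\Pi,\qquad\text{and put}\quad\Phi=\frac{K_t(t-1,z_{t-1})}{M_t(t-1,z_{t-1})}.
$$
Then $Q$ has mass at most $2$, and $0\le\Phi\le C$ by Lemma \ref{l:contact}(a). By \eqref{e:mixture} and \eqref{e:tower}, we must estimate $Q(\Phi-\kappa)$.

The \textbf{state} at scale $j$ consists of $b$, the block $U$ containing $t$, the rows outside its window $[s,s']$, and the marker up to time $s$. It determines the states at all larger scales. Put $z=z_s$. Let $\alpha(y)$ be the weight of paths from the initial measure to $(y,s)$, and $\zeta(y)$ the weight of paths from $(y,s')$ to $(0,n)$, including rows $s$ and $s'$. Set
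$$
h(y)=\sigma^{-1}\log\alpha(z+\sigma^2y),\qquad g(y)=\sigma^{-1}\log\zeta(z+\sigma^2y),
$$
and let $h_0,g_0$ be their minima on $[-3,3]$. The state is \textbf{regular} if
\begin{equation}\label{e:regular}
h(y)\le h_0+k+y^2/100,\qquad g(y)\le g_0+k+y^2/100\qquad\text{for all }y.
\end{equation}
Fix a smooth nonincreasing function $\vartheta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
$$
\chi_j=\one(\text{the state is regular})\ \vartheta\big(\sigma^{-1}\log Z_b-h_0-g_0-k\big).
$$

\subsection{Most scales are regular}

\begin{lemma}\label{l:regular}
Outside a set of negligible $Q$-measure, $\chi_j=1$ for all but $CNk^{-1/4}$ of the scales $j\in[N/2,N]$.
\end{lemma}

\begin{proof}
Include in $Q$ the positions $y_1\le z_{t-1}<y_2$ of the two polymers at time $t-1$. By Lemma \ref{l:contact}(b) we may assume $y_2-y_1\le N$. Attach to $y_1$ a sample $X$ of $\sP_b(\cdot\mid X_{t-1}=y_1)$. There are at most $n$ times $t$, and $|b|\le Cn$. So any event for $(\omega,X)$ that is negligible under $P$ and $\sP_b$ is negligible under $Q$. We discard such events without further comment.

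Let $j_0=\lfloor N/4\rfloor$, and let $j_1$ be the largest integer with $2^{j_1}\le n^{0.9}/4$. Use the center $\lfloor y_1\rfloor$. Let $B_{j_0}$ be the shape variable of $W_{j_0}$. For $j_0<i\le j_1$, let $B_i$ be the sum of the shape variables of the two components of $W_i\setminus W_{i-1}$. For a fixed time and center these are at most $100N$ independent variables with bounded exponential moments. A union bound over times and centers lets us assume $\sum_iB_i\le k^{1/4}N$. Put
$$
B_j^*=\sum_i2^{-|i-j|/5}B_i .
$$
Then $\sum_jB_j^*\le Ck^{1/4}N$. It suffices to prove that $\chi_j=1$ whenever $B_j^*\le c\sqrt k$.

Split a path at the ends of the windows inside $W_j$ and use \eqref{e:comp}. A displacement $\Delta$ of a splitting point from the chord costs $c\Delta^2/2^j$, which dominates its effect on the logarithms in \eqref{e:shape}. So on all subintervals of $W_j$,
\begin{equation}\label{e:localshape}
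|F(y,\cdot\,;y',\cdot)|\le C2^{j/3}\Big(B_j^*+\log\big(2+2^{-2j/3}(|y-y_1|+|y'-y_1|)\big)\Big).
\end{equation}
Let $w_j=2^{j/3}|X_{s_j}-y_1|/(t-1-s_j)$. Apply \eqref{e:dev} to $X$ between times $s_{j+1}$ and $t-1$. For $j\ge N/2$ we get
$$
w_j\le2^{-1/3}w_{j+1}+C\sqrt{B_j^*+\log(2+w_{j+1})}\le2^{-1/4}w_{j+1}+CB_j^* .
$$
By \eqref{e:dev} on $[0,n]$, $w_{j_1}\le n^{0.07}$. For $j\le N+C$ we have $2^{-(j_1-j)/4}\le n^{-0.19}$, so iteration gives $w_j\le CB_j^*$. The same argument applies forward in time, and to a polymer through $y_2$. Thus at both ends of $W_j$, these polymers are within $C2^{2j/3}B_j^*$ of $y_1$.

The marker $z_{s_j}$ obeys the same bound. Indeed, by \eqref{e:dual}, for any $z$ determined by the environment and $y_1$,
$$
\Pi(z_{s_j}<z,\ z_{t-1}\ge y_1)\le\sP_b(X_{s_j}\le z\mid X_{t-1}=y_1),
$$
and there is a symmetric inequality for $y_2$.

Now fix a constant $j_*$ with $\lambda2^{j_*}\ge1000$. Write $[s,s']=W_j$ and $[S,S']=W_{j+j_*}$. Forcing a path through given points at these times can raise its log-weight by at most $CN$, by \eqref{e:comp}. Forcing it through the points of $X$ lowers the log-weight by at most $CN^2$, since the densities of a polymer at its own sample exceed $e^{-N^2}$. Hence for all $y$,
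\begin{align*}
\log\frac{\alpha(y)}{\alpha(X_s)}&\le T(X_s,s;X_{S'},S')-T(y,s;X_{S'},S')+CN^2,\\
\log\frac{\alpha(y)}{\alpha(X_s)}&\ge T(X_S,S;y,s)-T(X_S,S;X_s,s)-CN^2 .
\end{align*}
By \eqref{e:localshape}, the difference $h(y)-\sigma^{-1}\log\alpha(X_s)$ is at most $C(B_j^*)^2+y^2/100$ everywhere, and at least $-C(B_j^*)^2$ on $[-3,3]$. The same holds for $g$ and $\zeta(X_{s'})$. Finally,
$$
\log Z_b\le\log\alpha(X_s)+T(X_s,s;X_{s'},s')+\log\zeta(X_{s'})+CN^2\le\sigma\big(h_0+g_0+C(B_j^*)^2\big).
$$
So $\chi_j=1$ if $C(B_j^*)^2\le k$.
\end{proof}

\subsection{Proof of Theorem \ref{t:ratio}}

Given a state, let $E_W$ denote expectation over fresh rows in its window, and put
$$
\sM=\sum_{t\in U}M_t(s,z),\qquad\sK=\sum_{t\in U}K_t(s,z).
$$
By \eqref{e:tower}, the $Q$-integral of a function $\theta$ of the state and the rows in $W$ is obtained by integrating $E_W[\theta\sM]$ over states, against a measure of mass at most $Cn^2$. For $Q(\theta\Phi)$ one integrates $E_W[\theta\sK]$ instead.

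The next lemma says that every regular state contains a piece on which the ratio of $\sK$ to $\sM$ does not depend on the state. It is proved in Section \ref{s:regen}.

\begin{lemma}[Regeneration]\label{l:regen}
For each $j\in[N/2,N]$ there are a number $\kappa_{j,N}\in[0,C]$, depending only on $j$ and $N$, and a function $\theta_j\in[0,1]$ of the state and the rows in its window, such that for every state:
\begin{enumerate}
\item[(a)] $E_W[\chi_j\sM]\le N^{2/3}E_W[\theta_j\sM]$, up to a negligible error;
\item[(b)] $|E_W[\theta_j(\sK-\kappa_{j,N}\sM)]|\le Ce^{-k}E_W[\theta_j\sM]$, up to a negligible error;
\item[(c)] resampling the window of any block $U'\subset U$ of scale $j-\ell$ changes $\theta_j$ by at most $CN2^{-\ell/3}$ in $L^N(E_W)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:ratio}]
Let $\hat\theta_j$ be the average of $\theta_j$ over the rows in $W_{j-\ell}$. It is a function of the state at scale $j-\ell$. Since $M_t\le1$, part (c) gives $Q|\theta_j-\hat\theta_j|^N\le Cn^2(CN2^{-\ell/3})^N$. As $n^{1/N}\le C$, H\"older's inequality yields
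$$
Q|\theta_j-\hat\theta_j|\le CN2^{-\ell/3}\le N^{-10}.
$$

Divide $[N/2,N]$ into groups of $\ell$ consecutive scales and keep every second group. Number the kept groups from the largest scales down. Let $\kappa_N$ be a median of the $\kappa_{j,N}$ over kept scales. Let $\mathcal S_i$ be the set of scales in group $i$ with $\kappa_{j,N}\ge\kappa_N$. Together these sets contain at least $N/10$ scales. Put
$$
\Theta_i=\frac1\ell\sum_{j\in\mathcal S_i}\hat\theta_j,\qquad\Omega_i=\prod_{i'\le i}(1-\Theta_{i'}),
$$
and let $\Omega$ be the last of these products. Then $1=\Omega+\sum_i\Omega_{i-1}\Theta_i$. Because of the gaps between groups, $\Omega_{i-1}$ is a function of the state at every scale in group $i$. So we can multiply (a) and (b) by $\Omega_{i-1}$ and integrate over states. By Lemma \ref{l:regular} and (a),
$$
\frac N{20}\,Q(\Omega)\le\sum_i\sum_{j\in\mathcal S_i}Q(\Omega_{i-1}\chi_j)+1\le N^{2/3}\ell\sum_iQ(\Omega_{i-1}\Theta_i)+2\le3N^{2/3}\ell .
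$$
Thus $Q(\Omega)\le N^{-1/5}\le e^{-k}$. By (b),
$$
Q(\Phi-\kappa_N)\ge\sum_iQ\big(\Omega_{i-1}\Theta_i(\Phi-\kappa_N)\big)-CQ(\Omega)\ge-Ce^{-k}.
$$
The scales with $\kappa_{j,N}\le\kappa_N$ give the opposite bound. Therefore
\begin{equation}\label{e:kappaN}
\Big|\sum_{t\in\mathcal T}E[G(K_t-\kappa_NM_t)]\Big|\le Ce^{-k}.
\end{equation}

It remains to show that $\kappa_N$ converges. Let $N\le N'\le2N$. Take $n=2^{16N}$, $G=1$, $x=cn^{2/3}$, and let $\mathcal T$ be the union of the blocks of scale $2N$ in $[n^{0.9},n/2]$. These data are admissible for both $N$ and $N'$. If $c$ is small, Lemma \ref{l:coal} and \eqref{e:early} give $\sum_{\mathcal T}EM_t\ge1/2$. So $|\kappa_N-\kappa_{N'}|\le C\exp(-(\log N)^{1/30})$. This is summable along $N=2^i$, and hence $\kappa_N$ has a limit $\kappa$. For the same data, Lemma \ref{l:contact}(c) gives $\sum_{\mathcal T}EK_t\ge c$. Thus $\kappa>0$.
\end{proof}

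\section{Regeneration}\label{s:regen}

This section proves Lemma \ref{l:regen}. Fix $j\in[N/2,N]$. We measure time in units of $\tau$ and space in units of $\sigma^2$. Durations are rounded to whole numbers of rows.

The \textbf{score} of a set of paths is $\sigma^{-1}$ times the logarithm of its weight. Factors polynomial in $\tau$ change scores by $o(1)$. So the paths from $(x,s)$ to $(y,t)$ have score $F/\sigma-(y-x)^2/2(t-s)+o(1)$. We call the subtracted term the kinetic cost. A row separating two slabs is absorbed in an adjacent kernel. This changes scores by $o(1)$ and does not change cross ratios.

A path is \textbf{confined} if it stays in $[-k,k]$. The \textbf{near noise} is the white noise in $[-k-1,k+1]$, and the \textbf{far noise} is the rest. Weights of confined paths depend only on the near noise. Weights of paths avoiding $[-k-2,k+2]$ depend only on the far noise.

\subsection{Bottlenecks}

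Let $\mathcal P$ be one of the sets $\{0\}$, $\{\pm u\}$, $\{\pm2u\}$. With $c_0$ from \eqref{e:crossratio}, put $\eta=c_0k^{-8}$ and $S_p=[p-\eta,p+\eta]$. A \textbf{bottleneck slab} consists of $2k$ short pieces of duration $k^{-24}$, separated by $2k-1$ long pieces of duration $k^{-12}$.

For $p\in\mathcal P$, let $Z_p(x;y)$ be the weight of the confined paths across this slab that are in $S_p$ at the ends of all pieces. All other paths are called \textbf{stray}.

\begin{lemma}\label{l:bottle}
There is a number $G_{\mathcal P}\ge k^3$ such that the following both hold with probability at least $\exp(-k^{18})$.
\begin{enumerate}
\item[(a)] For each $p\in\mathcal P$, the integral of $Z_p$ has score $G_{\mathcal P}+O(k)$, and all cross ratios of $Z_p$ on $S_p^2$ are within $e^{-k}$ of $1$.
\item[(b)] For all $x,y$ and $\Delta\ge0$, the stray paths from $x$ to $y$ with oscillation at least $\Delta$ have score at most $G_{\mathcal P}-k^3/2-\Delta^2+\log(2+|x|)$.
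\end{enumerate}
The event (a) depends only on the near noise, and the event (b) is decreasing.
\end{lemma}

\begin{proof}
Write $l(x,y)=k^{-2}\log(2+|x|+|y|)$. In a short piece, consider three events.
\begin{enumerate}
\item[(i)] For each $p$, the paths from $p$ to $p$ that stay within $\eta/4$ of $p$ have score at least $2k^3$.
\item[(ii)] For all $x,y$, the paths from $x$ to $y$ that stay at distance at least $\eta/2$ from $\mathcal P$ have score at most $1+l(x,y)$.
\item[(iii)] $|F|/\sigma\le C_1k^3+l(x,y)$ for all $x,y$, on all subintervals.
\end{enumerate}
The fluctuations of the score in a short piece are of order $k^{-8}$. By Proposition \ref{p:lower}, the unrestricted score from $p$ to $p$ exceeds $3k^3$ with probability at least $\exp(-Ck^{33/2})$. By Proposition \ref{p:shape}, (iii) fails with much smaller probability if $C_1$ is large. On (iii), moving a distance $\eta/4$ costs $ck^8$, so the restriction in (i) is harmless. The events in (i) for different $p$ and the event (ii) depend on disjoint parts of the noise, and (ii) has probability at least $1/2$. So all three hold with probability at least $\exp(-Ck^{33/2})$.

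On these events, the integral of $Z$ over $S_p^2$ has a score $g_p\in[k^3+1,Ck^3]$. By the Lipschitz bound, the score of $Z(x;y)$ is at most $g_p+o(1)$ on $S_p^2$. If $|x-y|\le1$ and $(x,y)$ is in none of the squares $S_p^2$, the score is at most $2+l(x,y)$, since coming within $\eta/2$ of $\mathcal P$ costs $ck^8$. Fix the most likely value of $(\lfloor g_p\rfloor)_{p\in\mathcal P}$, which loses a polynomial factor in $k$. Impose the resulting event and its mirror image alternately on the short pieces. Then the sum of $\lfloor g_p\rfloor$ over the pieces is a constant $G_{\mathcal P}$, the same for each $p$.

In each long piece, require that $|F|/\sigma\le1+l(x,y)$ on all subintervals, and that all cross ratios on each $S_p^2$ are at least $1/4$. By \eqref{e:crossratio} this has probability at least $1/3$. The pieces are independent, so the total probability is at least $\exp(-k^{18})$.

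Crossing a long piece inside $S_p$ has score $O(1)$. This gives the score in (a). By the contraction theorem of \citet{Birkhoff}, a positive kernel with cross ratios at least $1/4$ contracts Hilbert's projective metric by a factor $1/3$, and no positive kernel expands it. This gives the cross ratios in (a). Confinement changes the kernel of each piece only by a factor $1-O(e^{-\sigma})$.

For (b), a path with oscillation $\Delta\ge u$ pays $ck^{11}\Delta^2$ and gains at most $Ck^4$ plus the logarithmic terms. A stray path with oscillation less than $u$ can collect the rewards $g_p$ for only one $p$, and it misses at least one of them. Such paths have score at most $G_{\mathcal P}-k^3+Ck+Ck^{-1}\log(2+|x|)$.
\end{proof}

On the event (a) we can write
\begin{equation}\label{e:rankone}
Z_p(x;y)=(1+O(e^{-k}))\,Z_p^{\rm in}(x)Z_p^{\rm out}(y),
\end{equation}
where $Z_p^{\rm in}$ is the first marginal of $Z_p$ and $Z_p^{\rm out}$ is its normalized second marginal.

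\subsection{Proof of Lemma \ref{l:regen}}

For an irregular state take $\theta_j=0$. Fix a regular state, and translate so that $U=[0,1)$ and $z=0$. The window is $[-\lambda,2+\lambda]$. In this proof $E$ and $P$ refer to the rows in the window. Put
$$
\tilde\chi=\vartheta\big(\sigma^{-1}\log Z_b-h_0-g_0-k-2\big),\qquad p_*=E\tilde\chi .
$$
The number $p_*$ may be very small, because paths far from $z$ may usually do better than paths near $z$. We will show that both sides of (a) are proportional to $p_*/\sigma$. If $p_*=0$, take $\theta_j=0$.

\medskip\noindent\textbf{Step 1: an upper bound.}
Let $a$ vanish at the ends of the window, equal $1$ on $[0,1]$, and be linear in between. Apply Lemma \ref{l:ibp} to $\log Z_b$ and $G=\tilde\chi\,\sP_b(X_s>z)$. By antisymmetry, only pairs of paths starting on opposite sides of $z$ contribute. So
$$
\sum_ta_tE[\tilde\chi K_t(s,z)]=E\big[\tilde\chi\,\sP_b(X_s>z)\,\partial^a\log Z_b\big].
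$$
By the Cameron--Martin formula, $\partial^a\log Z_b$ is the difference of the mean velocities of the polymer on $[-\lambda,0]$ and on $[1,2+\lambda]$, in the original units. It is always at most $Cn$. The polymer stays within distance $n^2$ of the origin, in the original units, up to probability $e^{-n}$. Also $B(W,0)\le N$ outside a negligible event. Then \eqref{e:dev} gives $|\partial^a\log Z_b|\le C\sqrt N/\sigma$. By Lemma \ref{l:contact}(c), up to a negligible error,
\begin{equation}\label{e:U}
E[\chi_j\sM]\le C\sqrt N\,p_*/\sigma .
\end{equation}

\medskip\noindent\textbf{Step 2: three bottlenecks.}
Divide the window into five consecutive slabs:
\begin{enumerate}
\item a bottleneck slab with $\mathcal P=\{\pm2u\}$;
\item a \textbf{steering slab} of duration $k^{-2}$;
\item a bottleneck slab with $\mathcal P=\{\pm u\}$;
\item an \textbf{inner slab}, which contains $[-\lambda/2,2]$;
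\item a bottleneck slab with $\mathcal P=\{0\}$.
\end{enumerate}
Let $\Gamma_1$ be the event that Lemma \ref{l:bottle}(a) holds in the three bottlenecks, and that for $|x|,|y|\le1$ the confined paths across the steering slab have score within $k$ of $-k^2(y-x)^2/2$. Let $\Gamma_2$ be the event that Lemma \ref{l:bottle}(b) holds in the three bottlenecks, and that $F/\sigma\le k\log(3+|x|+|y|)$ on all subintervals of the steering slab.

The event $\Gamma_1$ belongs to the $\sigma$-field $\cN$ of the near noise, and $\Gamma_2$ is decreasing. Neither depends on the inner slab. Put
$$
c_*=\tfrac12P(\Gamma_1\cap\Gamma_2)\ge e^{-k^{19}},\qquad\Gamma=\Gamma_1\cap\{P(\Gamma_2\mid\cN)\ge c_*\}.
$$
Then $P(\Gamma)\ge c_*$.

Consider two independent confined polymers in the inner slab, with initial densities $Z^{\rm out}_{-u}$ and $Z^{\rm out}_u$, and terminal density $Z^{\rm in}_0$. Let $Z_-$ and $Z_+$ be their partition functions. Let $\sM^\circ$ and $\sK^\circ$ be the sums of their $M_t$ and $K_t$ over $t\in U$, with $\sK^\circ$ truncated at twice the bound in Lemma \ref{l:contact}(a). These variables are $\cN$-measurable and do not involve the state. Define
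$$
\kappa_{j,N}=\frac{E[\sK^\circ\mid\Gamma]}{E[\sM^\circ\mid\Gamma]}.
$$
By \eqref{e:dev}, confinement has little effect with probability $1-o(1)$. So the denominator is at least $1/2$ by Lemma \ref{l:std}.

\medskip\noindent\textbf{Step 3: steering and the definition of $\theta_j$.}
Let $a$ now be $0$ before the steering slab, $1$ after it, and linear across it. For $|\beta|\le u/4$, view the environment in the \textbf{moving frame} $x\mapsto x+\beta a_t$. Its law is unchanged. In this frame $g$ is shifted by $\beta$, and a displacement $w$ across the steering slab has kinetic cost $k^2(w+\beta)^2/2$. Everything from Step 2, including the near and far noise, is now taken in the moving frame.

\textbf{Route $\pm$} consists of the confined paths that use $Z_{\pm2u}$, $Z_{\pm u}$ and $Z_0$ in the three bottlenecks. Let $c_\pm(\beta)$ be the weight of its first two slabs, with initial density $\alpha$ and terminal density $Z_{\pm u}^{\rm in}$. Put
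$$
\Delta(\beta)=\log\frac{c_+(\beta)}{c_-(\beta)},\qquad\pi_\beta=\frac{c_+(\beta)Z_+}{c_+(\beta)Z_++c_-(\beta)Z_-}.
$$
We differentiate in $\beta$ with the noise in the moving frame held fixed. The two routes have displacements $\mp u+O(\eta)$ in the steering slab. Hence
\begin{equation}\label{e:steer}
\Delta'(\beta)=\sigma k^2(2u+O(\eta)),\qquad\partial_\beta\pi_\beta=\Delta'(\beta)\,\pi_\beta(1-\pi_\beta).
\end{equation}

Let $B^+$ be the least number such that $F/\sigma\le B^+\log(3+|x|+|y|)$ on all subintervals of the inner slab. Let $B^-$ be the maximum of $-F/\sigma$ across the whole inner slab over $|x|,|y|\le1$. Put
$$
\vartheta_\beta=\vartheta(\max(B^+,B^-)-k),\qquad f_\beta=E[\tilde\chi\mid\text{far noise}],\qquad\Xi_\beta=\frac{c_*p_*\one_\Gamma\one_{\Gamma_2}f_\beta}{E[\one_{\Gamma_2}f_\beta\mid\cN]} .
$$
Both $\one_{\Gamma_2}$ and $f_\beta$ are decreasing in the far noise. By the Harris inequality the denominator is at least $c_*p_*$ on $\Gamma$. Thus
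\begin{equation}\label{e:Xi}
0\le\Xi_\beta\le1,\qquad E[\Xi_\beta\mid\cN]=c_*p_*\one_\Gamma .
\end{equation}
Finally, define
$$
\theta_j=\int_{-u/4}^{u/4}\frac{\Delta'(\beta)}{\sigma k^2}\,\Xi_\beta\,\vartheta_\beta\,d\beta\ \in[0,1],
$$
where for each $\beta$ the integrand is evaluated in its own moving frame.

\medskip\noindent\textbf{Step 4: the polymer follows a route.}
Suppose $\Xi_\beta\vartheta_\beta>0$. Let $G_*\ge3k^3$ be the sum of the three numbers $G_{\mathcal P}$. Include $h$ and $g$ in the scores, and subtract $h_0+g_0+G_*$. By \eqref{e:regular}, route $\pm$ then has score $-k^2(u\mp\beta)^2/2+O(k)$. The better route has score at least $-k^2u^2/2-Ck$. The remaining paths fall into four classes.
\begin{itemize}
\item Paths that avoid $[-k-2,k+2]$. Their weight depends only on the far noise. Since $f_\beta>0$, their score is at most $k+3-G_*$.
\item Paths that visit $[-k-2,k+2]$ and are stray in some bottleneck. Consider those whose largest distance from $0$ is in $[m,m+1]$. Their oscillations in the five slabs add up to at least $m-k-2$. This costs at least $(m-k-2)_+^2/10-Ck^2$. By \eqref{e:regular}, the boundary terms gain at most $2k+(m+2)^2/50$. By Lemma \ref{l:bottle}(b), the score is at most $-k^3/2+Ck^2-cm^2$, and we can sum over $m$.
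\item Paths that are never stray, but use opposite signs in the first two bottlenecks. Their kinetic cost in the steering slab is at least $3k^2u^2$.
\item Paths that are never stray, but leave $[-k,k]$ in the steering slab or the inner slab. They lose $ck^2$ against confined paths with the same endpoints in that slab.
\end{itemize}
So the polymer follows a route with probability $1-O(e^{-\sigma})$.

Route $-$ starts to the left of $z$, and route $+$ starts to the right. They are in the same order at the start $s_1$ of the inner slab. In the definitions of $\sM$ and $\sK$, switching lets us replace the condition of not meeting before $s_1$ by the factor $\operatorname{sign}(Y_{s_1}-X_{s_1})$. Now \eqref{e:rankone} for the last two bottlenecks gives
\begin{equation}\label{e:factor}
\begin{aligned}
\sM&=(1+O(e^{-k}))\,\pi_\beta(1-\pi_\beta)\,\sM^\circ+O(\tau e^{-\sigma}),\\
\sK&=(1+O(e^{-k}))\,\pi_\beta(1-\pi_\beta)\,\sK^\circ+O(\tau e^{-\sigma}).
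\end{aligned}
\end{equation}
The truncation of $\sK^\circ$ is inactive here, because the confined inner polymers are within $O(e^{-\sigma})$ of the unconfined ones in total variation.

\medskip\noindent\textbf{Step 5: averaging over $\beta$.}
For each $\beta$, change variables to the moving frame. By \eqref{e:steer} and \eqref{e:factor}, up to a negligible error,
$$
E[\theta_j\sM]=\frac{1+O(e^{-k})}{\sigma k^2}\,E\Big[\sM^\circ\int_{-u/4}^{u/4}E[\Xi_\beta\vartheta_\beta\mid\cN]\ \partial_\beta\pi_\beta\,d\beta\Big].
$$
Let $A_0\in\cN$ be the event that for $|x|,|y|\le1$, the confined paths across the inner slab have score in $[-k/2,k/2]$. On $A_0$ we have $B^-\le k$. On $\Gamma\cap A_0$ we have $\Delta(0)+\log(Z_+/Z_-)=O(k\sigma)$. So by \eqref{e:steer}, the integral $\int\partial_\beta\pi_\beta\,d\beta$, which always lies in $[0,1]$, is at least $1-e^{-\sigma}$ on $\Gamma\cap A_0$.

The variable $\Xi_\beta$ depends on the inner slab only through $f_\beta$, which is decreasing, while $B^+$ is increasing. By the Harris inequality and \eqref{e:Xi},
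$$
c_*p_*\one_\Gamma\big(1-\one_{A_0^c}-P(B^+>k\mid\cN)\big)\le E[\Xi_\beta\vartheta_\beta\mid\cN]\le c_*p_*\one_\Gamma .
$$
The two error terms do not depend on $\beta$ and are independent of $\Gamma$. Their means are at most $e^{-k}$ by Proposition \ref{p:shape}. Therefore, up to a negligible error,
$$
E[\theta_j\sM]=\frac{c_*p_*P(\Gamma)}{\sigma k^2}\big(E[\sM^\circ\mid\Gamma]+O(e^{-k})\big).
$$
The same formula holds with $\sK$ and $\sK^\circ$. This proves (b). Since $k^2c_*^{-2}\le N^{1/10}$, comparison with \eqref{e:U} proves (a).

\medskip\noindent\textbf{Step 6: stability.}
The resampled window $W'$ lies in the inner slab and has duration at most $3\cdot2^{-\ell}$. It affects the integrand of $\theta_j$ only through $f_\beta$ and $\vartheta_\beta$. Let $B,B'$ be the shape variables of $W'$ before and after resampling. In every environment, at least half the weight of a polymer is carried by paths within $n^2$ original units of its chord. So resampling changes a score from $x$ to $y$ by at most
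$$
C2^{-\ell/3}\big(B+B'+N+\log(3+|x|+|y|)\big).
$$
Since $\|B\|_N\le CN$, the variables $B^+$, $B^-$ and $\sigma^{-1}\log Z_b$ change by at most $CN2^{-\ell/3}$ in $L^N$. The same then holds for $\vartheta_\beta$ and $\tilde\chi$, and for $f_\beta$ by Jensen's inequality. This proves (c).\qed

\section{The one-point tail}\label{s:onepoint}

We first compare finite $n$ with $\Lambda$. Let $0<q\le1$ and $n\ge2$. Repeated doubling in \eqref{e:comp} gives
\begin{equation}\label{e:super}
\log Ee^{qH_n}\le n\Lambda(q)+Cq\log n .
\end{equation}
In the other direction, cut a long path into pieces of duration $n$, and record its positions in intervals of length $w\ge1$. Since $y\mapsto y^q$ is subadditive,
\begin{equation}\label{e:sub}
e^{n\Lambda(q)}\le(Cw)^q\sum_{i\in\mathbb Z}e^{-q(|i|-1)_+^2w^2/2n}\ E\exp\Big(q\sup_{[0,w]^2}F(\cdot,0;\cdot,n)\Big).
\end{equation}
With $w=1$ and the Lipschitz bound, this yields
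\begin{equation}\label{e:sub1}
\log Ee^{qH_n}\ge n\Lambda(q)-C\log(n/q).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:cubic}]
Set $D=2\kappa$. In Theorem \ref{t:ratio} we take $N=\lfloor\frac18\log_2n\rfloor$, and let $\mathcal T$ be the union of the blocks of scale $N$ in $[n^{0.9},n/2]$.

By \eqref{e:force}, $\partial_xE(F_x-F_0)^2=2\sum_t(1-t/n)EK_t$. Let $n^{0.63}\le x\le x_n$. By \eqref{e:early} and Lemma \ref{l:coal}, the meeting time lies in $\mathcal T$ and is $o(n)$ with probability $1-o(1)$. So Lemma \ref{l:contact}(a) and Theorem \ref{t:ratio} with $G=1$ show that the derivative tends to $2\kappa$. For smaller $x$ it is bounded. This proves the first claim.

For the second claim, fix a small $\e>0$ and then a large $A$. Let $q\to0$, and put
$$
n=\lceil Aq^{-3}\log(1/q)\rceil,\qquad x=\e qn,\qquad\eta=A^{-1/3}qn .
$$
We compute the $P_q$-mean of $\mathcal D=T(0,0;0,n)-T(x,0;0,n)$ in two ways.

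\medskip\noindent\textbf{The force.}
By Proposition \ref{p:moments}, the density $G=dP_q/dP$ satisfies $EG^2\le n^{CA}$, so it is admissible. Consider a starting point in $[n^{0.63},x]$. By \eqref{e:end}, $\sum_t(t/n)E_qK_t\le\e$. By Lemma \ref{l:coal}, $E_q\sP(t^*>n/3)\le C\e$. With \eqref{e:early} and Theorem \ref{t:ratio}, the right side of \eqref{e:slope} is $q(\kappa+O(\e))$. Since $x^2/2n=\e qx/2$,
\begin{equation}\label{e:way1}
E_q\mathcal D=qx\,(\kappa+O(\e)).
\end{equation}

\medskip\noindent\textbf{The geometry.}
Let $\delta_\pm=\pm(\Lambda((1\pm\e)q)-\Lambda(q))/\e q$. Both are comparable to $q^2$, by convexity. We claim that with $P_q$-probability $1-O(1/n)$ the following hold.
\begin{enumerate}
\item[(i)] With $\sP$-probability at least $1/2$, for all $0<s<n$ we have $|X_s|\le\eta$ and
$$\delta_-s-q\eta\le F(0,0;X_s,s)\le\delta_+s+q\eta.$$
\item[(ii)] $F\ge-q\eta$ for all endpoints in $[-qn,qn]\times[0,n]$.
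\item[(iii)] For $y\in[2\eta,3\eta]$ and $s\le n$, the paths from $(x,0)$ to $(y,s)$ that stay to the right of $2\eta$ have log-weight at most $-(x-y)^2/2s+q\eta$.
\end{enumerate}
Let $Z$ be the partition function of $X$, and $Z'$ the weight of the paths violating (i). Then $E_q[Z'/Z]\le E_q[(Z'/Z)^q]=E(Z')^q/EZ^q$. Split $Z'$ according to the time $s$ and the position $y$ of a violation, to precision $1/n$. By \eqref{e:super} and \eqref{e:sub1}, each term contributes at most
$$
n^Ce^{-qy^2/4n-s\Lambda(q)}E[e^{qH_s};\text{violation}].
$$
The terms with $|y|>\eta$ sum to at most $n^Ce^{-q\eta^2/8n}$. For the others, Chernoff's bound with \eqref{e:super} at $(1\pm\e)q$ gives $n^Ce^{-\e q^2\eta}$. Both are below $n^{-2}$ for large $A$. This proves the claim for (i).

Under $P$, the events (ii) and (iii) fail with probability at most $n^{-c\sqrt A}$, by Proposition \ref{p:shape}. The event (ii) is increasing, so it is at least as likely under $P_q$. The event (iii) is independent of the weight of the paths in $[-\eta,\eta]$, and on (i) this weight is at least $Z/2$. So the $P_q$-probability that (i) holds and (iii) fails is at most twice the $P$-probability that (iii) fails. The claim follows.

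Work on these three events. Take $s=\lceil x/\sqrt{2\delta_+}\rceil<n$, and a point $y$ as in (i) where $X_s$ has density at least $1/4\eta$. Send a path from $(x,0)$ through $(y,s)$. By \eqref{e:comp} and (ii),
$$
\mathcal D\le\delta_+s+x^2/2s+Cq\eta\le\sqrt{2\delta_+}\,x+Cq\eta .
$$
For the lower bound, note that steps longer than $\eta$ carry a negligible part of the weight. So the polymer from $(x,0)$ is at some $(y,s)$ with $y\in[2\eta,3\eta]$ just before it first goes below $2\eta$. By (iii) and \eqref{e:comp},
$$
\mathcal D\ge\min_{y,s}\big[T(0,0;y,s)+(x-y)^2/2s\big]-Cq\eta .
$$
Let $s_0=\lceil\eta/q\rceil$. If $s\ge2s_0$, follow a path from (i) until time $s-s_0$ and then use (ii). This gives $T(0,0;y,s)\ge\delta_-s-Cq\eta$. If $s<2s_0$, then by (ii) the bracket is at least $x^2/8s_0-q\eta$, which exceeds $\sqrt{2\delta_-}\,x$ for large $A$. Thus $\mathcal D\ge\sqrt{2\delta_-}\,x-Cq\eta$.

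Always $|\mathcal D|\le Cn$, so these two bounds hold for $E_q\mathcal D$ as well. Choose $A$ so large that $\eta\le\e x$, and compare with \eqref{e:way1}:
$$
\sqrt{2\delta_-}\le q(\kappa+C\e),\qquad\sqrt{2\delta_+}\ge q(\kappa-C\e).
$$
Since $\Lambda$ is convex and $\e$ is arbitrary, its one-sided derivatives at $q$ are asymptotic to $\kappa^2q^2/2$. Hence $\Lambda(q)\sim\kappa^2q^3/6=D^2q^3/24$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tail}]
Suppose $q\to0$ and $q^3n\to\infty$. Use \eqref{e:sub} with $w=n^{2/3}$, so that the sum over $i$ is bounded. The oscillation of $F$ on the square is sub-Gaussian at scale $n^{1/3}$. By H\"older's inequality, for every $\e>0$,
$$
n\Lambda(q)\le\frac{\log Ee^{(1+\e)qH_n}}{1+\e}+C_\e q^2n^{2/3}.
$$
The last term is $o(q^3n)$. With \eqref{e:super} and Theorem \ref{t:cubic}, we get $\log Ee^{qH_n}\sim D^2q^3n/24$. For fixed $\theta>0$ and $q=\theta a_n/r_n$, this reads
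$$
a_n^{-1}\log E\exp(\theta a_nH_n/r_n)\to\theta^3/12 .
$$
The Legendre transform of $\theta^3/12$ is $\frac43\rho^{3/2}$. Chernoff's bound and the usual tilting argument give
\begin{equation}\label{e:onepoint}
P(H_n\ge\rho r_n)=\exp\big(-(\tfrac43\rho^{3/2}+o(1))a_n\big),\qquad\rho>0 .
\end{equation}
Take $\rho=1$ and $r_n=z_n(D^2n/2)^{1/3}$.
\end{proof}

\section{The large deviation upper bound}\label{s:upper}

For $\bu=(x,s;y,t)$ and $e\in\mathcal C$, let $\Theta(e,\bu)=(e(\bu)-d(\bu))_+^{3/2}/\sqrt{t-s}$. The length $|\pi|_e$ of a path is the infimum, over partitions, of the sum of $e$ over its chords. We use two deterministic results of \citet{DDV}.
\begin{enumerate}
\item[(D1)] (Proposition 5.2, Theorem 6.3, Proposition 6.9.) The rate function $I$ is good. If $\mathcal K(\mu)<\infty$, then $|\pi|_{e_\mu}=|\pi|_d+\mu(\mathfrak g\pi)$ for all $\pi\in H^1$.
\item[(D2)] (Definitions 4.1 and 5.1, Lemma 5.3, Theorem 6.3.) Let $e\ge d$ satisfy $e(p;q)=\max_z[e(p;z,r)+e(z,r;q)]$ at all intermediate times $r$. Suppose that $\frac43\sum_i\Theta(e,\bu_i)\le m$ in two cases: when the time intervals of the $\bu_i$ have disjoint interiors, and when the $\bu_i$ are the chords of finitely many disjoint $H^1$ paths along a sufficiently fine common partition. Then $I(e)\le m$.
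\end{enumerate}

\subsection{Exponential tightness}

Write $f_n=\cL_n-d$, and fix a bounded time interval. By Proposition \ref{p:shape}, for large $H$ and outside an event of probability $\exp(-cH^{3/2}a_n)$,
\begin{equation}\label{e:tight}
|f_n(x,s;y,t)|\le(t-s+2/n)^{1/4}\big(H+\log(2+|x|+|y|)\big)
\end{equation}
on this interval. Here $c$ depends on the interval. By \eqref{e:comp}, $\cL_n$ satisfies the composition law at times in $n^{-1}\mathbb Z$ up to $o(1)$. On the event \eqref{e:tight}, bounded endpoints have bounded maximizers.

This implies asymptotic equicontinuity on bounded sets, as in Lemma 4.3 of \citet{DDV}. If $t-s\le3\delta$, then $f_n=O(\delta^{1/4})$. Otherwise, split two nearby point pairs at common times close to $s+\delta$ and $t-\delta$. The middle terms agree, and the end terms are within $O(\delta^{1/4})$ of values of $d$, which is uniformly continuous there.

Hence $\cL_n$ is exponentially tight in the Polish space $\mathcal C$. Every subsequence then has a further subsequence satisfying a large deviation principle with some good rate function $I'$; see Theorem 3.7 of \citet{FK}. It remains to prove $I'=I$. By \eqref{e:tight}, every $e$ with $I'(e)<\infty$ satisfies the exact composition law.

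\subsection{Proof that $I'\ge I$}

Call point pairs $\bu_1,\dots,\bu_m$ \textbf{$(\eta,\delta)$-separated} if they have durations at most $\delta$, and any two whose time intervals overlap have the same interval and chords at distance at least $\eta$. By exponential tightness we may round times to $n^{-1}\mathbb Z$.

Restrict the paths for each $\bu_i$ to the tube of radius $\eta/3$ around its chord. The restricted free energies are independent. Shear each chord to a vertical segment and apply \eqref{e:dev}. This shows that restriction changes each $f_n(\bu_i)$ by $o(1)$, outside an event of probability
\begin{equation}\label{e:tube}
\exp\big(-(c\eta^3\delta^{-2}-o(1))a_n\big).
\end{equation}
Upward deviations of $f_n(\bu_i)$ are given by \eqref{e:onepoint}, and downward deviations are bounded by Proposition \ref{p:shape}. Applying these to small neighbourhoods of $e$, we get
\begin{equation}\label{e:ball}
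I'(e)\ge\min\bigg(\frac{c\eta^3}{\delta^2},\ \sum_i\Big[\tfrac43\Theta(e,\bu_i)+c\,\frac{(d(\bu_i)-e(\bu_i))_+^{3/2}}{\sqrt{t_i-s_i}}\Big]\bigg).
\end{equation}
If no time intervals overlap, no restriction is needed and the first term can be dropped.

Let $I'(e)<\infty$. Suppose that $e(\bu)<d(\bu)-\e$ for some $\bu$. By continuity this holds for $m$ distinct horizontal translates of $\bu$, for any $m$. Cut their chords into pieces of a small duration $\delta$. By the reverse triangle inequality, the deficits $d-e$ add up to at least $\e$ along each chord. Jensen's inequality and \eqref{e:ball} give $I'(e)\ge cm\e^{3/2}/\sqrt{t-s}$. Since $m$ is arbitrary, this is a contradiction. So $e\ge d$.

The chords of finitely many disjoint paths along a fine common partition are $(\eta,\delta)$-separated, with $\eta$ fixed and $\delta$ as small as we like. So \eqref{e:ball} verifies the hypothesis of (D2) with $m=I'(e)$. Thus $I(e)\le I'(e)$.

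\section{The large deviation lower bound}\label{s:lower}

Let $e=e_\mu$ have finite rate. We show that $I'(e)\le I(e)$. As in \citet{DDV}, we first plant enough weight to get a metric above $e$, and then use strict monotonicity of the entropy.

Exhaust the network carrying $\mu$ by an increasing sequence of finite families of disjoint arcs with dyadic end times. Cut the $m$-th family along a fine dyadic partition into arcs $\pi_i$ with chords $\bu_i$. We let the mesh tend to $0$ with $m$, and take it so small that the constant $c\eta^3\delta^{-2}$ in \eqref{e:tube} exceeds $I(e)$. By Jensen's inequality,
$$
\frac43\sum_i\frac{\mu(\mathfrak g\pi_i)^{3/2}}{\sqrt{t_i-s_i}}\le I(e).
$$
So by \eqref{e:onepoint} and \eqref{e:tube},
$$
P\big(f_n(\bu_i)\ge\mu(\mathfrak g\pi_i)\text{ for all }i\big)\ge\exp\big(-(I(e)+o(1))a_n\big).
$$
This event corresponds to a closed subset of $\mathcal C$. That set therefore contains some $e_m$ with $I'(e_m)\le I(e)$. As $I'$ is good, the $e_m$ have a limit point $e'$, and
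$$
I(e')\le I'(e')\le I(e).
$$
In particular $e'=e_{\mu'}$ with $\mathcal K(\mu')\le\mathcal K(\mu)$.

Let $\pi$ be an interior arc of the network with dyadic end times and chord $\bu$. For large $m$, the reverse triangle inequality gives $e_m(\bu)\ge|\pi|_d+\mu(\mathfrak g\pi)$. This passes to $e'$, and to all arcs by continuity. Hence $|\pi|_{e'}\ge|\pi|_d+\mu(\mathfrak g\pi)$ for all arcs of the network, and (D1) gives $\mu'\ge\mu$. Together with $\mathcal K(\mu')\le\mathcal K(\mu)$, this forces $\mu'=\mu$. So $e'=e$ and $I'(e)\le I(e)$. This completes the proof of Theorem \ref{t:main}.\qed

\section{Large deviations of the polymer path}\label{s:path}

\begin{proof}[Proof of Theorem \ref{t:path}]
Let $\pi_n$ be the rescaled polymer, and let $\bu_0=(0,0;0,1)$. Given the environment, the joint density of $\pi_n$ at finitely many times in $n^{-1}\mathbb Z$ is
\begin{equation}\label{e:quenched}
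\exp\Big(-r_n\Big[\cL_n(\bu_0)-\sum_i\cL_n(\bu_i)+o(1)\Big]\Big),
\end{equation}
where the $\bu_i$ are the consecutive chords. Note that $r_n/a_n\to\infty$.

On the event \eqref{e:tight}, formula \eqref{e:quenched} gives $|\pi_n(t)-\pi_n(s)|^2\le CH|t-s|$ at all such times, outside $\sP$-probability $e^{-r_n}$. The Brownian bridges in between are uniformly $o(1)$ with superexponential probability. So the pair $(\cL_n,\pi_n)$ is exponentially tight. Let $I'(e,\pi)$ be its rate function along a subsequence.

By Theorem \ref{t:main}, $\min_\pi I'(e,\pi)=I(e)$. By \eqref{e:quenched}, $I'(e,\pi)=\infty$ unless $\pi$ is an $e$-geodesic. So the path rate $J'(\pi)=\min_eI'(e,\pi)$ is at least $J(\pi)$. Also $J'(\pi)\le I(e)$ whenever $\pi$ is the unique $e$-geodesic. If $\pi$ is a geodesic of $e_\mu$, then adding a small constant density to $\mu$ along $\pi$ makes it the unique geodesic and changes the entropy arbitrarily little, as in Section 9 of \citet{DDV}. Thus $J'=J$.
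\end{proof}

\end{document}
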